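\documentclass[12pt]{amsart}

\usepackage{amssymb,amsfonts,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{defi}{Definition}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dbm}{\delta_{\rm BM}}

\begin{document}

\title[The reverse Faber--Krahn inequality in the plane]{The reverse Faber--Krahn inequality in the plane and its stability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
Among planar convex bodies of area one, the first Dirichlet eigenvalue is
smallest for the circular disc, and it has no upper bound. We prove that every
such body has an affine image of area one whose eigenvalue is at most that of
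the equilateral triangle, or that of the square if the body is centrally
symmetric. This settles the planar case of the reverse Faber--Krahn problem.
Both inequalities come with stability estimates of optimal order.
\end{abstract}

\section{Introduction and history}

How high can the fundamental tone of a convex membrane of unit area be? Long
and thin membranes show that there is no bound at all. However, such a membrane
can be made round by a linear map. The meaningful question is how high the
tone can remain after the most favourable linear map has been applied.

Our standard references are A. Henrot \cite{Hen06} and G. P\'olya, G. Szeg\H{o}
\cite{PoS51} for eigenvalues, and P.L. Duren \cite{Dur83} for conformal maps.
We identify $\R^2$ with $\C$, and write $\D$ for the open unit disc. A {\em
convex disc} is a compact convex set $K\subset\R^2$ with non-empty interior. Its
area is $A(K)$, and
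\[
\lambda(K)=\min\Big\{\int_K|\nabla u|^2\,dA:\ u\in H^1_0({\rm int}\,K),\
\int_Ku^2\,dA=1\Big\}
\]
is its first Dirichlet eigenvalue. For the unit disc, this equals $j_0^2$, where
$j_0=2.4048\ldots$ is the first positive zero of the Bessel function $J_0$.

\begin{defi}
For a convex disc $K$, let
\[
\Lambda(K)=\inf\{\lambda(\Phi K)\,A(\Phi K):\ \Phi\in{\rm GL}_2\}.
\]
\end{defi}

Since $\lambda A$ is invariant under similarities, $\Lambda$ is an affine
invariant. Below we recall what is known about its extremal values. Our
theorems are stated in Section~\ref{results} and proved in
Sections~\ref{secsystem}--\ref{seceigen}, and two consequences are drawn in
Section~\ref{seccor}.

\bigskip
\noindent {\bf 1.1.} {\em Minimisers.} The lower bounds are classical, see
\cite{Hen06} and \cite{PoS51}.

\begin{theorem}[Faber, Krahn, P\'olya, Szeg\H{o}]\label{classical}
For any convex disc $K$, we have $\lambda(K)A(K)\geq\pi j_0^2$, with equality
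for circular discs. Among triangles, the minimum of $\lambda A$ is
$4\pi^2/\sqrt3$, attained by the equilateral triangle. Among quadrilaterals it
is $2\pi^2$, attained by the square.
\end{theorem}

Thus $\Lambda$ is minimal for ellipses, where it is $18.16\ldots$. It equals
$2\pi^2=19.73\ldots$ for parallelograms, and $4\pi^2/\sqrt3=22.79\ldots$ for
triangles. A proof of the analogous statement for $n$-gons has recently been
announced by Y. Li \cite{Li26}.

\bigskip
\noindent {\bf 1.2.} {\em Reverse inequalities.} The model for upper bounds is
the reverse isoperimetric inequality, which goes back to F. Behrend
\cite{Beh37} in the plane and is due to K. Ball \cite{Bal91} in general. Every
convex body has an affine image whose isoperimetric ratio is at most that of
the regular simplex, and the cube takes over this role among centrally symmetric
bodies. The corresponding problem for the eigenvalue was raised by D. Bucur and
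I. Fragal\`a \cite{BuF16}, and the expected answer is the same.

\begin{conj}[Reverse Faber--Krahn inequality]\label{rfk}
Every convex body $K\subset\R^d$ has an affine image of volume one whose first
Dirichlet eigenvalue is at most that of the regular simplex of volume one. If
$K$ is centrally symmetric, then the simplex may be replaced by the cube.
\end{conj}

A. Naor \cite{Nao24} showed that even a version of the symmetric case with an
extra absolute constant has consequences for randomised clustering and
Lipschitz extension.

To our knowledge, both statements have been open already for $d=2$. The closest
results are due to Bucur and Fragal\`a. In \cite{BuF16}, they established a
reverse Faber--Krahn inequality for axisymmetric octagons by a partly numerical
argument, and deduced a Mahler type inequality for axisymmetric convex discs. In
\cite{BuF18}, they solved the planar problem with the Cheeger constant in place
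of $\lambda$. For general convex discs, the largest inscribed ellipse and the
volume ratio bounds of \cite{Bal91} give
$\Lambda(K)\leq3\sqrt3\,j_0^2=30.05\ldots$, and
$\Lambda(K)\leq4j_0^2=23.13\ldots$ in the symmetric case. For the
Monge--Amp\`ere eigenvalue, which needs no affine normalisation, the
extremality of triangles was proved by C. Gu \cite{Gu26}.

\bigskip
\noindent {\bf 1.3.} {\em Linear systems.} Our argument has a parallel in the work of
G. Ambrus and K.J. B\"or\"oczky \cite{AmB14} on random simplices. Following S.
Campi, A. Colesanti and P. Gronchi \cite{CCG99}, they place a convex disc in a
linear shadow system, in which parallel chords slide with constant speeds. The
area is preserved, and the functional under study is a convex function of time.
A quantitative form of this convexity shows that the functional falls short of
its value on triangles by a multiple of the squared distance from a triangle.

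Shadow systems do settle Conjecture~\ref{rfk} for quadrilaterals. Up to an
affine map, any convex quadrilateral occurs in the shadow system joining an
equilateral triangle to one of its Steiner symmetrals, and the eigenvalue does
not increase along the way, by F. Brock \cite{Bro95}. We do not know how to
continue this argument, because $\Lambda$ is an infimum, and its convexity along
shadow systems is unclear.

Here we let the exterior angles move
linearly instead of the chords, by means of the Schwarz--Christoffel formula.
Such a system preserves Dirichlet integrals instead of the area, and
$-\log\lambda$ is convex along it. The underlying principle is the
transplantation of P\'olya and M. Schiffer \cite{PoS54}. If the system starts at
the equilateral triangle, then convexity bounds the growth of the eigenvalue by
the initial slope, and this slope can be estimated explicitly. A stability
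estimate shows that the loss of area outweighs the growth. Thus stability is
needed here even for the plain inequality.

\section{Main results}\label{results}

First, we confirm Conjecture~\ref{rfk} in the plane. Our method does not apply
in higher dimensions.

\begin{theorem}\label{main}
For any convex disc $K$,
\[
\Lambda(K)\leq\frac{4\pi^2}{\sqrt3},
\]
with equality if and only if $K$ is a triangle. If $K$ is centrally symmetric,
then
\[
\Lambda(K)\leq2\pi^2,
\]
with equality if and only if $K$ is a parallelogram.
\end{theorem}

Second, both inequalities are stable. The {\em Banach--Mazur distance}
$\dbm(K,M)$ is the least $t\geq1$ such that some affine image of $M$ is
contained in $K$, while a homothetic copy of this image with ratio $t$ contains
$K$. By John's theorem, it is at most $4$ for any two convex discs. Let $P_3$ be
an equilateral triangle, and let $P_4$ be a square.

\begin{theorem}\label{mainstab}
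There is an absolute constant $\gamma>0$ with the following property. If $K$ is
a convex disc and $\dbm(K,P_3)=1+\delta$, then
\[
\Lambda(K)\leq(1-\gamma\delta^2)\,\frac{4\pi^2}{\sqrt3}.
\]
If $K$ is centrally symmetric and $\dbm(K,P_4)=1+\delta$, then
\[
\Lambda(K)\leq(1-\gamma\delta^2)\,2\pi^2.
\]
In neither case can the exponent $2$ be lowered.
\end{theorem}

Theorem~\ref{main} follows from Theorems~\ref{classical} and \ref{mainstab}.
The two cases are proved side by side, with $m=3$ referring to general convex
discs and $m=4$ to centrally symmetric ones.

\section{Linear systems and conformal maps}\label{secsystem}

A holomorphic function $f$ on $\D$ with $f(0)=0$ and $f'(0)=1$ is a conformal map
onto a convex domain if and only if $1+zf''/f'$ has positive real part
\cite[Chapter~2]{Dur83}. In this case, $f(r\D)$ is convex for every $r<1$. By the
Herglotz representation, these maps correspond bijectively to the probability
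measures $\nu$ on $\partial\D$, through the formula
\begin{equation}\label{SC}
\log f'(z)=-2\int\log(1-z\bar\zeta)\,d\nu(\zeta)
=2\sum_{n\geq1}\frac{c_n}n\,z^n,
\end{equation}
where $c_n=\int\bar\zeta^{\,n}\,d\nu(\zeta)$. We write $K_\nu$ for the closure
of $f(\D)$. If $K_\nu$ is a polygon, then \eqref{SC} is the
Schwarz--Christoffel formula, and the masses of $2\pi\nu$ are the exterior
angles. Every convex disc is similar to some $K_\nu$.

We shall also use the function $\omega:\D\to\D$ defined by
\begin{equation}\label{omega}
1+\frac{zf''}{f'}=\frac{1+\omega}{1-\omega}.
\end{equation}
If $c_1=\ldots=c_{k-1}=0$, then Schwarz's lemma gives $\omega(z)=z^kb(z)$, where
$b$ is holomorphic, $|b|\leq1$ and $b(0)=c_k$.

For $m=3,4$, let $\nu_m$ be the uniform measure on the $m$th roots of unity. The
corresponding map $f_m$ has derivative $(1-z^m)^{-2/m}$, and we take
$P_m=K_{\nu_m}$. Its circumradius is $B(\frac1m,1-\frac2m)/m$, where $B$ is the
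beta function. Hence $\alpha_m=A(P_m)/\pi$ satisfies
\begin{equation}\label{alpha}
\begin{split}
\alpha_3&=\frac{\sqrt3}{12\pi}B(\tfrac13,\tfrac13)^2\in(1.2905,\,1.2906),\\
\alpha_4&=\frac1{8\pi}B(\tfrac14,\tfrac12)^2\in(1.0942,\,1.0943).
\end{split}
\end{equation}

Let $K_\sigma$ and $K_\nu$ be convex discs, with maps $g$ and $f$. The {\em linear
system} joining them consists of the sets $K(t)=K_{(1-t)\sigma+t\nu}$,
$t\in[0,1]$. The map belonging to $K(t)$ has derivative $(g')^{1-t}(f')^t$. By
H\"older's inequality, $K(t)$ has finite area, and so it is a convex disc.

\begin{lemma}\label{convex}
Along a linear system, $-\log\lambda(K(t))$ is a convex function of $t$. Let $u$
be the first eigenfunction of $K_\sigma$ with $\int u^2\,dA=1$, and let
$d\mu=(u\circ g)^2|g'|^2\,dA$. If $\log(1-|z|)$ is $\mu$-integrable, then
\begin{equation}\label{tangent}
\log\frac{\lambda(K_\nu)}{\lambda(K_\sigma)}\leq
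-2\int_\D\log\left|\frac{f'}{g'}\right|d\mu .
\end{equation}
\end{lemma}

\begin{proof}
Since the Dirichlet integral is conformally invariant, $1/\lambda(K(t))$ is the
supremum of
\[
M_v(t)=\int_\D v^2\,|g'|^{2-2t}\,|f'|^{2t}\,dA
\]
over all $v\in H_0^1(\D)$ with $\int|\nabla v|^2\,dA=1$. Each $\log M_v$ is convex
by H\"older's inequality, which gives the first statement. For
$v=\lambda(K_\sigma)^{-1/2}u\circ g$, we have $M_v(0)=1/\lambda(K_\sigma)$, and
the tangent of $\log M_v$ at $0$ yields \eqref{tangent}. Explicitly, by Jensen's
inequality,
\[
\frac{\lambda(K_\sigma)}{\lambda(K_\nu)}\geq\frac{M_v(1)}{M_v(0)}
=\int_\D\left|\frac{f'}{g'}\right|^2d\mu
\geq\exp\left(2\int_\D\log\left|\frac{f'}{g'}\right|d\mu\right).
\]
The last integral exists, since $|\log f'|$ and $|\log g'|$ are at most
$-2\log(1-|z|)$ by \eqref{SC}.
\end{proof}

If $K_\sigma$ is the unit disc, then $\mu$ is radial and the integral in
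\eqref{tangent} vanishes. This recovers the bound of P\'olya and Szeg\H{o},
\begin{equation}\label{radial}
\lambda(K_\nu)\leq j_0^2 .
\end{equation}

Next, we choose the affine position to be used in the proof.

\begin{defi}
A convex disc $K_\nu$ is {\em $3$-balanced} if $c_1=c_2=0$ and $c_3\geq0$. It is
{\em $4$-balanced} if $f$ is odd, $c_1=c_2=c_3=0$ and $c_4\geq0$.
\end{defi}

\begin{lemma}\label{position}
Every convex disc has a $3$-balanced affine image. Every centrally symmetric
convex disc has a $4$-balanced affine image.
\end{lemma}

\begin{proof}
Consider first a convex disc $K_\nu$ with $c_1=0$, and put $a=|c_2|$. If $a=1$,
then $\omega=c_2z^2$ and $f'=1/(1-c_2z^2)$, so $f$ is unbounded. Hence $a<1$.
For $|z|=r$, the Schwarz--Pick lemma gives $|\omega(z)|\leq r^2(a+r)/(1+ar)$,
and thus \eqref{omega} yields
\[
\left|\frac{f''(z)}{f'(z)}\right|\leq
\frac{2r(a+r)}{(1-r)(1+(1+a)r+r^2)}\leq\frac{2(1+a)}{3+a}\cdot\frac1{1-r}.
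\]
Integrating twice, we obtain
\begin{equation}\label{bounded}
|f(z)|\leq\frac{3+a}{1-a}.
\end{equation}
Also, $|\omega(z)|<r^2$ implies $|f''/f'|<2r/(1-r^2)$, and therefore
\begin{equation}\label{unique}
(1-|z|^2)\,|f'(z)|<1\quad\mbox{for $z\neq0$.}
\end{equation}

Now let $F$ map $\D$ conformally onto the interior of a convex disc $M$. The
conformal radius of $M$ at $F(z)$ is $(1-|z|^2)|F'(z)|$. By Schwarz's lemma and
Koebe's theorem, it lies between one and four times the distance of $F(z)$ from
$\partial M$. So it has a maximum $\varrho(M)$, which is between one and four
times the inradius. The point $F(0)$ is critical for the conformal radius if and
only if $F''(0)=0$, and then it is the unique maximum point by \eqref{unique}.
(This uniqueness is due to H.R. Haegi \cite{Hae51}.) Hence there is exactly one
such map $F$ with $F''(0)=0$ and $F'(0)>0$. Let $f_M=(F-F(0))/F'(0)$, and let
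$q(M)=\bar c_2$, where $c_2$ belongs to $f_M$. By uniqueness and
Carath\'eodory's kernel theorem, $q(M)$ depends continuously on $M$.

Let $r_0\D\subset K\subset R_0\overline{\D}$, as we may assume after a
translation. For $w\in\D$, let $M_w$ be the image of $K$ under the linear map
$x\mapsto x+w\bar x$. We claim that
\begin{equation}\label{boundary}
q(M_{w_n})\to w\quad\mbox{whenever $w_n\to w\in\partial\D$.}
\end{equation}
Write $w_n=|w_n|e^{2i\theta_n}$ with $\theta_n\to\theta$. The $n$th map
multiplies lengths by $1+|w_n|$ in the direction $e^{i\theta_n}$, and by
$1-|w_n|$ in the direction $ie^{i\theta_n}$. Therefore
\[
(1-|w_n|)r_0\leq\varrho(M_{w_n})\leq4(1-|w_n|)R_0 .
\]
Put $h_n=f_{M_{w_n}}$. It follows that the diameter of $h_n(\D)$ tends to
infinity, while its width in the direction $ie^{i\theta_n}$ is at most
$2R_0/r_0$. By \eqref{bounded}, any limit point of the sequence $q(M_{w_n})$ has
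the form $\zeta^2$ with $|\zeta|=1$. Along the corresponding subsequence, the
functions $\omega$ converge locally uniformly to $\bar\zeta^2z^2$, and so
$h_n(r\zeta)\to\zeta\,{\rm artanh}\,r$ for every $r\in(0,1)$. The bound on the
width forces $\zeta=\pm e^{i\theta}$, which proves \eqref{boundary}.

Thus $w\mapsto q(M_w)$ extends to a continuous map of $\overline\D$ which is the
identity on $\partial\D$. Such a map has a zero. For this $w$, the map
$f=f_{M_w}$ satisfies $c_1=c_2=0$. If $K$ is centrally symmetric, then $f$ is odd
by uniqueness, and hence $c_3=0$ as well. Finally, replacing $f(z)$ by
$e^{-i\phi}f(e^{i\phi}z)$ rotates the image and multiplies $c_n$ by
$e^{in\phi}$, so we can achieve $c_m\geq0$.
\end{proof}

\section{Stability of the area inequality}\label{secarea}

In this section and the next one, $m\in\{3,4\}$ and $K=K_\nu$ is an
$m$-balanced convex disc with map $f$. We put
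\[
c=c_m\in[0,1]\qquad\mbox{and}\qquad\eps=1-\frac{A(K)}{A(P_m)}.
\]
We show that $\eps\geq0$, and that $\eps$ controls both $1-c$ and the distance
of $K$ from $P_m$. The first proof starts from the coefficient inequalities of
J. Clunie and F.R. Keogh \cite{ClK60}.

\begin{lemma}\label{area}
We have $\eps\geq\kappa_m(1-c^2)$, where $\kappa_3=0.104$ and $\kappa_4=0.031$.
\end{lemma}

\begin{proof}
Let $f'(z)=\sum a_nz^n$ and $x_n=|a_n|^2$. By \eqref{SC}, we have $x_0=1$,
$x_1=\ldots=x_{m-1}=0$ and $x_m=4c^2/m^2$. Moreover,
\[
\frac{A(K)}\pi=1+\sum_{n\geq m}\frac{x_n}{n+1}.
\]
Equation \eqref{omega} can be written as $zf''=\omega\,(2f'+zf'')$, that is,
\[
\sum_{n\geq1}na_nz^n=z^mb(z)\sum_{n\geq0}(n+2)a_nz^n .
\]
For $k\geq m$, the terms of degree at most $k$ do not change if the sum on the
right is cut off after $n=k-m$. Since $|b|\leq1$, Parseval's identity gives
\[
S_k:=\sum_{n=0}^{k-m}(n+2)^2x_n-\sum_{n=m}^kn^2x_n\geq0 .
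\]
Note that $S_m=4(1-c^2)$. We set $S_{m-1}=0$.

We add up these inequalities with suitable weights. For $n\geq m$, let
\begin{equation}\label{weights}
w_n=\sum_{j\geq0}\frac1{(n+jm)^2(n+jm+1)}
\prod_{i=0}^{j-1}\left(1+\frac2{n+im}\right)^2 .
\end{equation}
The terms are $O(j^{4/m-3})$, so the series converges. Each term decreases in
$n$, and
\begin{equation}\label{recursion}
n^2w_n=\frac1{n+1}+(n+2)^2w_{n+m}.
\end{equation}
The non-zero Taylor coefficients of $f_m'$ obey $(n+m)a_{n+m}=(n+2)a_n$.
Comparing this with \eqref{weights}, we see that
\begin{equation}\label{wm}
4w_m=\alpha_m-1.
\end{equation}
For $k\geq2m$, it follows from \eqref{recursion} that
\begin{align*}
\sum_{n=m}^kw_n(S_n-S_{n-1})
&=4w_m+\sum_{n=m}^{k-m}(n+2)^2w_{n+m}x_n-\sum_{n=m}^kn^2w_nx_n\\
&\leq4w_m-\sum_{n=m}^k\frac{x_n}{n+1}.
\end{align*}
By partial summation, the left hand side is
$w_kS_k+\sum_{n=m}^{k-1}(w_n-w_{n+1})S_n$. Letting $k\to\infty$ and using
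\eqref{wm}, we obtain
\begin{equation}\label{deficit}
\alpha_m\,\eps\geq\sum_{n\geq m}(w_n-w_{n+1})S_n ,
\end{equation}
where every term is non-negative.

Let $m=3$. The numbers $W_n=(n+1)/(2n^3)$ satisfy
\[
n^2W_n-\frac1{n+1}-(n+2)^2W_{n+3}=\frac{11n+27}{2n(n+1)(n+3)^3}>0 .
\]
By induction on the number of terms, every partial sum of \eqref{weights} is at
most $W_n$. In particular, $4w_4\leq5/32$. The first term of \eqref{deficit}, together with
\eqref{wm} and \eqref{alpha}, now gives
\[
\eps\geq\frac{\alpha_3-1-5/32}{\alpha_3}\,(1-c^2)\geq0.104\,(1-c^2).
\]

Let $m=4$. Since $f$ is odd, $x_1=x_5=0$, and so $S_5=S_4$. The terms with $j=0$
in \eqref{weights} show that $w_4-w_6\geq\frac1{80}-\frac1{252}$. Hence the first
two terms of \eqref{deficit} give
\[
\eps\geq\frac{43}{1260\,\alpha_4}\,(1-c^2)\geq0.031\,(1-c^2).\qedhere
\]
\end{proof}

From now on, $C$ denotes an absolute constant, whose value may change from line
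to line.

\begin{lemma}\label{distance}
We have $\dbm(K,P_m)\leq1+C\sqrt\eps$.
\end{lemma}

\begin{proof}
We may assume that $\eps$ is small. Writing $\zeta=e^{i\theta}$, we have by
Lemma~\ref{area}
\begin{equation}\label{concentration}
\int(1-\cos m\theta)\,d\nu=1-c\leq C\eps .
\end{equation}

Let $\mathcal T$ be the $2m$-dimensional space spanned by $\sin m\theta$ and the
real trigonometric polynomials of degree less than $m$. As $K$ is $m$-balanced,
$\nu$ and $\nu_m$ agree on $\mathcal T$. A trigonometric polynomial of degree at
most $m$ with double zeros at all $m$th roots of unity is a multiple of
$1-\cos m\theta$, which does not belong to $\mathcal T$. Therefore the values and
first derivatives of an element of $\mathcal T$ at these roots can be prescribed
arbitrarily.

Suppose that a smooth real function $\chi$ on the circle satisfies $|\chi|\leq M$
everywhere, and $|\chi'|,|\chi''|\leq M$ within angular distance $\pi/(2m)$ of
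the roots. If $\tau\in\mathcal T$ agrees with $\chi$ to first order at the roots,
then $|\chi-\tau|\leq CM(1-\cos m\theta)$. Thus \eqref{concentration} yields
\begin{equation}\label{test}
\left|\int\chi\,d(\nu-\nu_m)\right|\leq CM\eps .
\end{equation}

Let $e_k=e^{(2k+1)\pi i/m}$, $k=1,\ldots,m$. These are the outer normals of the
sides of $P_m$. For $z=re_k$ with $0<r<1$, we apply \eqref{test} to the real and
the imaginary part of $\log(1-z\bar\zeta)$. By \eqref{SC},
\[
\left|\log\left|\frac{f'(z)}{f_m'(z)}\right|\right|\leq C\eps\log\frac2{1-r}
\qquad\mbox{and}\qquad
\left|\arg\frac{f'(z)}{f_m'(z)}\right|\leq C\eps .
\]
On this radius, $0<f_m'\leq1$. For small $\eps$, it follows that
\[
|f'(z)-f_m'(z)|\leq C\eps\,(1-r)^{-1/2}\log\frac2{1-r},
\]
and integration gives $|f(z)-f_m(z)|\leq C\eps$.

The convex set $f(r\D)$ has outer unit normal $n_k=zf'(z)/|zf'(z)|$ at $f(z)$,
and $|n_k-e_k|\leq C\eps$. Hence $f(r\D)$ lies in each of the half-planes
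$\la x,n_k\ra\leq\rho+C\eps$, where $\rho$ is the inradius of $P_m$. Their
intersection is contained in $P'=(1+C\eps)P_m$. Letting $r\to1$, we obtain
$K\subset P'$, and consequently $A(P'\setminus K)\leq C\eps$.

If a vertex of $P'$ is at distance $s$ from $K$, then
$A(P'\setminus K)\geq\min\{s^2,1\}/C$. So all vertices of $P'$ are within
$C\sqrt\eps$ of $K$, and we conclude that
\[
(1-C\sqrt\eps)P_m\subset K\subset(1+C\eps)P_m.\qedhere
\]
\end{proof}

\section{Stability of the eigenvalue inequality}\label{seceigen}

We apply Lemma~\ref{convex} to the linear system which starts at $P_m$ and ends
at $K$. Accordingly, $u$ is the normalised first eigenfunction of $P_m$, and
\[
d\mu=(u\circ f_m)^2|f_m'|^2\,dA,\qquad\mu_n=\int_\D z^n\,d\mu .
\]
Since $u$ is bounded and $|f_m'|^2\in L^{4/3}(\D)$, the function $\log(1-|z|)$
is $\mu$-integrable. By symmetry, $\mu_n$ is real, and it vanishes unless $m$
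divides $n$.

\begin{lemma}\label{positive}
We have $\mu_n\geq0$ for every $n\geq0$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the class of continuous functions on $\D$ whose Fourier
coefficients on every circle $|z|=r<1$ are non-negative. It is closed under
products. It contains $|f_m'|^2$, because $f_m'$ has non-negative Taylor
coefficients. For $0<r<s<1$, the Green function of $\D$ at the points
$re^{i\theta}$ and $se^{i\phi}$ is
\[
\frac1{2\pi}\left(\log\frac1s+\sum_{n\geq1}
\frac{(r/s)^n-(rs)^n}n\cos n(\theta-\phi)\right),
\]
and all its coefficients are non-negative.

Define $v_0=1$, and let $v_{k+1}$ be the Green potential of $|f_m'|^2v_k$. By
induction, $v_k\in\mathcal C$, and therefore
$\int z^nv_k^2|f_m'|^2\,dA\geq0$. On the other hand, $v_k\circ f_m^{-1}$ is the
$k$th iterate of the inverse Dirichlet Laplacian of $P_m$, applied to the
constant $1$. Hence $\lambda(P_m)^k\,v_k\circ f_m^{-1}$ tends to a non-zero
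multiple of $u$ in $L^2(P_m)$, and the statement follows.
\end{proof}

The initial slope of the linear system will be controlled by
\[
\beta_m=\frac4m\sum_{j\geq1}j\,\mu_{mj}.
\]
This sum can be evaluated in closed form. For the facts on elliptic and Bessel
functions used below, see \cite[Chapters 17 and 20]{WhW27}.

\begin{lemma}\label{slope}
We have
\[
\beta_3=\frac{\pi^2}{15\alpha_3^3}-\frac2{15}<0.173
\qquad\mbox{and}\qquad
\beta_4=\frac{\pi}{24\alpha_4^2}-\frac1{12}<0.027 .
\]
\end{lemma}

\begin{proof}
Define $Z=(f_m^{-1})^m$ and $H=Z/(1-Z)^2$ on $P_m$. We move $P_m$, together with
the functions $Z$, $H$ and $u$, by a rotation and a translation so that $[0,\ell]$
becomes one of its sides. Put $N=2m/(m-2)$, so $N=6$ for the triangle and $N=4$
for the square. The reflections in the sides generate a tiling of the plane,
whose vertices form the lattice $L=\ell\Z+\ell e^{2\pi i/N}\Z$.

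The function $H$ is invariant under the rotations of $P_m$, and it is conjugated
by the reflections of $P_m$. It is negative on the open sides, and equals $-1/4$
at their midpoints. By Schwarz reflection, $H$ extends to a holomorphic function
on $\C\setminus L$, which is $L$-periodic and invariant under multiplication of
the variable by $e^{2\pi i/N}$. Integrating $f_m'$ near $z=1$, we find that
$|1-Z(x)|\sim((m-2)|x|)^{N/2}$ as $x\to0$. Consequently,
\[
H(x)=-(m-2)^{-N}x^{-N}+O(1).
\]

Let $\wp$ be the Weierstrass function of $L$. By the rotational symmetry of $L$,
we have $\wp^{N/2}=x^{-N}+O(1)$. Multiplication by $e^{2\pi i/m}$ preserves $L$,
fixes the centre of $P_m$ modulo $L$, and multiplies $\wp$ by
$e^{-4\pi i/m}\neq1$. So $\wp$ vanishes at the centre, as does $H$. By
Liouville's theorem,
\[
H=-(m-2)^{-N}\wp^{N/2}.
\]
Now we use $\wp'^2=4\wp^3-g_2\wp-g_3$ at $\ell/2$, where $\wp'=0$ and $H=-1/4$.
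If $m=3$, then $g_2=0$, hence $g_3=1$ and $\wp^{(4)}=120\wp^3-12$. If $m=4$, then
$g_3=0$, hence $g_2=16$ and $\wp''=6\wp^2-8$. Since
$\wp^{(N-2)}(x)=(N-1)!\sum_{y\in L}(x-y)^{-N}$, we arrive at
\begin{equation}\label{lattice}
H(x)=
\begin{cases}
\displaystyle-\sum_{y\in L}(x-y)^{-6}-\frac1{10}&\mbox{if $m=3$,}\\[4mm]
\displaystyle-\frac1{16}\sum_{y\in L}(x-y)^{-4}-\frac1{12}&\mbox{if $m=4$.}
\end{cases}
\end{equation}

The function $u^2$ extends by reflection to a constant multiple of an
$L$-periodic trigonometric polynomial $U$, given below, and $U(x)=O(|x|^N)$ at
$0$. In particular, $u^2/|1-Z|^2$ is bounded on $P_m$. For $0<r<1$, we have
$|1-Z|\leq2|1-rZ|$ and
\[
\sum_{j\geq1}j\,r^j\mu_{mj}=\int_{P_m}\frac{rZ}{(1-rZ)^2}\,u^2\,dA .
\]
Let $r\to1$, using Lemma~\ref{positive} on the left and dominated convergence on
the right. If $\Omega$ is a fundamental parallelogram of $L$, we obtain
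\begin{equation}\label{mean}
\frac m4\,\beta_m=\int_{P_m}Hu^2\,dA=\frac{\int_\Omega HU\,dA}{\int_\Omega U\,dA}.
\end{equation}

By periodicity,
\[
\int_\Omega U(x)\sum_{y\in L}(x-y)^{-N}\,dA=\int_\C U(x)\,x^{-N}\,dA=:I,
\]
and the latter integral converges absolutely. We compute it in polar coordinates,
integrating over the angle first. The constant term of $U$ contributes nothing.
Since
\[
\int_0^\infty J_N(t)\,t^{1-N}\,dt=\frac1{2^{N-1}(N-1)!},
\]
a term $\cos\la\xi,x\ra$ with $\xi\in\C\setminus\{0\}$ contributes
\begin{equation}\label{wave}
\frac{2\pi\,i^N}{2^{N-1}(N-1)!}\cdot\frac{\bar\xi^{\,N}}{|\xi|^2}.
\end{equation}

Let $m=3$. Put $s=4\pi/(\sqrt3\,\ell)$ and $\xi_j=ise^{2\pi ij/3}$ for $j=1,2,3$.
Lam\'e's eigenfunction of the triangle is
\[
\sum_j\sin\la\xi_j,x\ra=-4\prod_j\sin\tfrac12\la\xi_j,x\ra ,
\]
and its square is
\[
U=\frac32-\frac12\sum_j\cos\la2\xi_j,x\ra+\sum_{j<k}\cos\la\xi_j-\xi_k,x\ra
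-\sum_j\cos\la\xi_j,x\ra .
\]
For the three types of frequencies, $\bar\xi^{\,6}/|\xi|^2$ equals $-16s^4$,
$9s^4$ and $-s^4$, respectively. Therefore \eqref{wave} gives
\[
I=-\frac\pi{1920}\,(24+27+3)\,s^4=-\frac{4\pi^5}{5\ell^4}.
\]
Furthermore, $\int_\Omega U\,dA=3\sqrt3\,\ell^2/4$ and
$\ell^2=4\pi\alpha_3/\sqrt3$. By \eqref{lattice} and \eqref{mean},
\[
\frac34\,\beta_3=\frac{16\pi^5}{15\sqrt3\,\ell^6}-\frac1{10}
=\frac{\pi^2}{20\alpha_3^3}-\frac1{10}.
\]

Let $m=4$, and put $s=2\pi/\ell$. Here $U=(1-\cos sx_1)(1-\cos sx_2)$, where
$x=x_1+ix_2$. The frequencies $s$ and $is$ have coefficient $-1$, and
$\bar\xi^{\,4}/|\xi|^2=s^2$ for them. The frequencies $(1\pm i)s$ have coefficient
$1/2$, and $\bar\xi^{\,4}/|\xi|^2=-2s^2$. Hence
$I=-\pi s^2/6=-2\pi^3/(3\ell^2)$. As $\int_\Omega U\,dA=\ell^2=\pi\alpha_4$, we
obtain
\[
\beta_4=\frac{\pi^3}{24\ell^4}-\frac1{12}=\frac\pi{24\alpha_4^2}-\frac1{12}.
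\]
The numerical bounds follow from \eqref{alpha}.
\end{proof}

We can now weigh the growth of the eigenvalue against the loss of area.

\begin{lemma}\label{product}
If $K$ is $m$-balanced, then
\[
\lambda(K)A(K)\leq e^{-\eps/25}\,\lambda(P_m)A(P_m).
\]
\end{lemma}

\begin{proof}
The inequality $1-\cos jt\leq j^2(1-\cos t)$ shows that
\[
1-{\rm Re}\,c_{mj}=\int(1-\cos mj\theta)\,d\nu\leq j^2(1-c).
\]
We insert the series \eqref{SC} into \eqref{tangent}. It may be integrated term
by term, as $\log(1-|z|)$ is $\mu$-integrable. By Lemma~\ref{positive},
\[
\log\frac{\lambda(K)}{\lambda(P_m)}\leq
\frac4m\sum_{j\geq1}\frac{\mu_{mj}}j\,(1-{\rm Re}\,c_{mj})\leq\beta_m(1-c).
\]
Together with Lemma~\ref{area} and $1-\eps\leq e^{-\eps}$, this yields
\begin{equation}\label{compare}
\log\frac{\lambda(K)A(K)}{\lambda(P_m)A(P_m)}\leq
-\left(1-\frac{\beta_m}{\kappa_m(1+c)}\right)\eps .
\end{equation}
If $m=4$, then $\beta_4/\kappa_4<27/31<24/25$ by Lemma~\ref{slope}. If $m=3$ and
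$c\geq3/4$, then
\[
\frac{\beta_3}{\kappa_3(1+c)}<\frac{0.173}{0.182}<\frac{24}{25}.
\]
In both cases, \eqref{compare} gives the statement.

There remains the case $m=3$ and $c<3/4$, in which we start the linear system at
the unit disc instead. Lemma~\ref{area} gives $\eps\geq0.104\cdot7/16=0.0455$.
Therefore, by \eqref{radial} and \eqref{alpha},
\[
\frac{\lambda(K)A(K)}{\lambda(P_3)A(P_3)}\leq
\frac{\sqrt3\,j_0^2\,\alpha_3}{4\pi}\,(1-\eps)
\leq1.029\,(1-\eps)\leq e^{0.029-\eps}\leq e^{-\eps/3}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mainstab}]
Both $\Lambda(K)$ and $\delta$ are affine invariants, so by Lemma~\ref{position}
we may assume that $K$ is $m$-balanced. Then $0\leq\eps<1$ by Lemma~\ref{area},
and $\delta^2\leq C\eps$ by Lemma~\ref{distance}. Thus Lemma~\ref{product} yields
\[
\Lambda(K)\leq\lambda(K)A(K)\leq\left(1-\frac\eps{50}\right)\lambda(P_m)A(P_m)
\leq(1-\gamma\delta^2)\,\lambda(P_m)A(P_m).
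\]

For the optimality of the exponent, we cut off corners, as in \cite{AmB14}. If
$K\subset P$, then the monotonicity of $\lambda$ gives
\begin{equation}\label{monotone}
\Lambda(K)\geq\frac{A(K)}{A(P)}\,\Lambda(P).
\end{equation}
Let $s>0$ be small. In both examples below, $\delta\to0$ as $s\to0$.

Let $T$ be a triangle with a vertex at the origin, and let $K$ be the closure of
$T\setminus sT$. Then $A(K)=(1-s^2)A(T)$, while a largest triangle in $K$ has area
$(1-s)A(T)$. Hence $(1+\delta)^2\geq1+s$, and so $s\leq3\delta$. By
\eqref{monotone}, $\Lambda(K)\geq(1-9\delta^2)\Lambda(T)$.

In the symmetric case, let $K$ be obtained from $[-1,1]^2$ by removing isosceles
right triangles with legs $s$ at two opposite vertices. Then $A(K)=4-s^2$, while
a largest parallelogram in $K$ has area $4-2s$. Hence $(1+\delta)^2\geq1+s/2$, and
so $s\leq6\delta$. By \eqref{monotone}, $\Lambda(K)\geq(1-9\delta^2)\,2\pi^2$.
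\end{proof}

\section{The conformal radius and the affine Poincar\'e inequality}\label{seccor}

Recall that $\varrho(K)$ is the maximal conformal radius of $K$. By the area
formula, $A(K)\geq\pi\varrho(K)^2$, with equality for circular discs. A balanced
convex disc has $\varrho(K)=1$ by \eqref{unique}. Thus Lemmas~\ref{position},
\ref{area} and \ref{distance} provide a reverse inequality.

\begin{coro}
There is an absolute constant $\gamma>0$ such that every convex disc $K$ with
$\dbm(K,P_3)=1+\delta$ has an affine image $K'$ satisfying
\[
A(K')\leq(1-\gamma\delta^2)\,\alpha_3\,\pi\varrho(K')^2 .
\]
If $K$ is centrally symmetric, then the same holds with $P_4$ and $\alpha_4$ in
place of $P_3$ and $\alpha_3$.
\end{coro}

Finally, Theorem~\ref{main} can be stated without reference to affine images.
For $u\in H^1_0({\rm int}\,K)$, let $G(u)=\int_K\nabla u\otimes\nabla u\,dA$. If
$\det\Phi=1$, then the Dirichlet integral of $u\circ\Phi^{-1}$ is the trace of
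$\Phi^{-\top}G(u)\,\Phi^{-1}$, and for $u\neq0$ its minimum over $\Phi$ is
$2\sqrt{\det G(u)}$. Therefore $\Lambda(K)/(2A(K))$ is the best constant in the
affine $L^2$ Poincar\'e inequality on $K$, which was studied by J. Haddad, C.H.
Jim\'enez and M. Montenegro \cite{HJM21}.

\begin{coro}
For any convex disc $K$,
\[
\inf\Big\{\sqrt{\det G(u)}:\ u\in H^1_0({\rm int}\,K),\ \int_Ku^2\,dA=1\Big\}
\leq\frac{2\pi^2}{\sqrt3\,A(K)},
\]
with equality if and only if $K$ is a triangle. For centrally symmetric $K$, the
bound improves to $\pi^2/A(K)$, with equality if and only if $K$ is a
parallelogram.
\end{coro}

\end{document}
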